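\documentclass[11pt]{amsart}

\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CC}{\mathbb C}
\newcommand{\RR}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\TP}{\mathbb{TP}}
\newcommand{\TT}{\mathbb T}
\newcommand{\cT}{\mathcal T}
\newcommand{\cO}{\mathcal O}
\newcommand{\fp}{\mathfrak p}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\adeg}{adeg}
\DeclareMathOperator{\length}{length}

\title{Representing Tropical Varieties by Circuits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that for a projective variety of degree $\delta$ over any valued field, the circuits of degree $\delta$ in its ideal form a tropical basis. Its tropicalization is therefore the preimage of a single tropical linear space under the $\delta$-th Veronese map. The degree is optimal in every codimension, even for smooth complete intersections. The proof rests on a bound for the nilpotents in a flat limit, obtained from big Cohen--Macaulay algebras.
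\end{abstract}

\maketitle

\section{Introduction}

Let $\TT=\RR\cup\{\infty\}$, and let $\TP^{n-1}$ be the set of vectors in $\TT^n$ with at least one finite coordinate, modulo $\RR(1,\dots,1)$. Fix a field $K$ with a valuation $\val:K\to\TT$, and write $K[x]=K[x_1,\dots,x_n]$. The valuation may be trivial, and the characteristics of $K$ and its residue field are arbitrary. The \emph{tropical hypersurface} $\cT(f)$ of a form $f=\sum c_ux^u$ consists of the points $w\in\TP^{n-1}$ at which
$$\min_u\,(\val(c_u)+u\cdot w)$$
is infinite or is attained by two different exponents $u$. Here $0\cdot\infty=0$.

The \emph{tropical variety} $\cT(I)$ of a proper homogeneous ideal $I\subset K[x]$ is the intersection of the sets $\cT(f)$ over all forms $f\in I$. It records the valuations of the zeros of $I$ over extensions of $K$; see \cite{MS}. A \emph{tropical basis} of $I$ is a finite set of forms in $I$ whose tropical hypersurfaces intersect in $\cT(I)$. Some authors also ask that it generate $I$, which can be arranged by appending generators. A \emph{circuit} of the graded piece $I_D$ is a non-zero element whose set of monomials is minimal under inclusion. Up to scaling there are finitely many, and they are found by linear algebra.

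The circuits of a linear space form a tropical basis. This representation, studied by Yu and Yuster \cite{YY}, reduces questions about tropical linear spaces to questions about valuated matroids. For other varieties, tropical bases exist by \cite{BJSST}, and Hept and Theobald \cite{HT} constructed short ones of high degree. Alessandrini and Nesci \cite{AN} bounded the degree needed for a saturated ideal by the Gotzmann number of its Hilbert polynomial. For a curve of degree $\delta$ and arithmetic genus $g$ this number is $\binom{\delta}{2}+1-g$. For constant coefficients, Joswig and Schr\"oter \cite{JS} proved the bound
$$2n\left(\frac{d^{n-r}+d}{2}\right)^{2^{r-1}}$$
for an ideal of dimension $r\geq1$ generated in degrees at most $d$. They asked whether a tropical basis can be obtained from generators without computing a Gr\"obner basis.

Our main result, Theorem \ref{main}, is that the description of tropical linear spaces by circuits extends to all varieties. \emph{If $I$ is the ideal of a projective variety of degree $\delta$, then the circuits of $I_\delta$ form a tropical basis of $I$.} The bound does not involve the number of variables, the dimension, or the degrees of the generators. It is attained by smooth complete intersections of every multidegree (Proposition \ref{sharp}). It cannot be deduced from a bound on regularity or on Gr\"obner bases, since even the generators of a prime ideal have degrees that are not bounded by any polynomial in $\delta$ \cite{MP}.

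Section 2 reduces the problem to finding monomials in initial ideals. In Section 3 we prove the algebraic statement behind the main result: if a variety degenerates to a cycle $\sum m_jZ_j$, then the limit of its ideal contains $\prod I(Z_j)^{m_j\deg Z_j}$. Section 4 contains the results on tropical bases. There we also show that for an ideal with $s$ generators of degree at most $d$, the circuits of degree $d^{\min(s,n)}$ form a tropical basis. This answers the question of Joswig and Schr\"oter. Section 5 gives an application to amoebas of complex varieties.

\section{Circuits and witnesses}

Call a form $f=\sum c_ux^u$ a \emph{witness} for $w$ if $w\notin\cT(f)$. This means that one of the numbers $\val(c_u)+u\cdot w$ is finite and smaller than all the others. The corresponding $x^u$ is the \emph{leading monomial} of the witness. A finite set of forms in $I$ is a tropical basis exactly when it contains a witness for every point outside $\cT(I)$.

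A product of witnesses for $w$ is again a witness for $w$. Every variable $x_i$ with $w_i\neq\infty$ is a witness, so if $I_D$ contains a witness for $w$, then so does $I_{D+1}$. The next lemma is a version of the well-known fact that circuits cut out a tropical linear space.

\begin{lemma}\label{circuit}
Let $W\subset K[x]_D$ be a subspace, and let $K'$ be a valued extension of $K$. If $W\otimes K'$ contains a witness for $w$, then some circuit of $W$ is a witness for $w$.
\end{lemma}

\begin{proof}
The dimension of the part of $W$ supported on a given set of monomials does not change under field extension. So the circuits of $W\otimes K'$ are multiples of circuits of $W$, and we may assume $K'=K$.

Let $f=\sum c_vx^v\in W$ be a witness with minimal support, and let $x^u$ be its leading monomial. Suppose $f$ is not a circuit. Then the elements of $W$ supported within the support of $f$ form a space of dimension at least two. This space contains some $g=\sum b_vx^v\neq0$ with $b_u=0$. Among the ratios $c_v/b_v$ with $b_v\neq0$, let $\lambda$ be one of largest valuation. Then $\val(\lambda b_v)\geq\val(c_v)$ for all $v$. Passing from $f$ to $f-\lambda g$ keeps the coefficient of $x^u$ and does not lower the valuation of any coefficient. Hence $f-\lambda g$ is a witness with smaller support, a contradiction.
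\end{proof}

Let $\cO$ be the valuation ring of $K$ and $k$ its residue field. The \emph{reduction} $\bar I\subset k[x]$ of a homogeneous ideal $I$ is the image of $I\cap\cO[x]$. It is also called the flat limit of $I$, or the initial ideal at $w=0$. Each graded piece of $\cO[x]/(I\cap\cO[x])$ is finitely generated and torsion-free over a valuation ring, hence free. So $I$ and $\bar I$ have the same Hilbert function.

A form is a witness for $w=0$ exactly when some scalar multiple of it lies in $\cO[x]$ and reduces to a monomial. Therefore
\begin{equation}\label{monomial}
I_D\text{ contains a witness for }0\iff \bar I_D\text{ contains a monomial}.
\end{equation}

A variety of degree $\delta$ is the set-theoretic intersection of the cones of degree $\delta$ over it \cite{Mu}, so it is natural to look for witnesses among these cones. They are not enough, even if we allow linear combinations.

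\begin{example}
Give $\CC$ the trivial valuation, and let $I$ be the ideal of the three points $(0:1:1)$, $(1:0:1)$, $(1:1:0)$. The only cubic monomial in $I$ is $x_1x_2x_3$. Up to scaling, it is the only cubic witness for $0$ in $I$. Substitute $x_1=y_2+y_3$, $x_2=y_1+y_3$, $x_3=y_1+y_2$, so that the points become the coordinate points. The cone over them with vertex $(a_1:a_2:a_3)$ has equation
$$(a_2y_3-a_3y_2)(a_3y_1-a_1y_3)(a_1y_2-a_2y_1).$$
Its coefficient of $y_1y_2y_3$ is $0$, as noted in \cite[Section 4]{Ko2}. The same coefficient of $x_1x_2x_3$ is $2$. So the witness is not in the span of the cones. \qed
\end{example}

\section{Reductions of unmixed ideals}

The \emph{dimension} and \emph{degree} of $I$ will mean the Krull dimension and the multiplicity of $K[x]/I$. In dimension zero the multiplicity is the length. The ideal is \emph{unmixed} if all its associated primes have the same dimension. These notions are not affected by extension of the field.

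Suppose $I$ has dimension $r$ and $K[x]/I$ is finite over $K[z]=K[z_1,\dots,z_r]$, where the $z_i$ are linear forms. Then $\deg I$ is the rank of $K[x]/I$ over $K[z]$, and $I$ is unmixed if and only if this module is torsion-free.

\begin{theorem}\label{limit}
Suppose $k$ is algebraically closed. Let $I\subset K[x]$ be an unmixed homogeneous ideal of dimension $r$ and degree $\delta$. Let $P_1,\dots,P_m$ be the minimal primes of $\bar I$ of dimension $r$, and put
$$e_j=\length\,(k[x]/\bar I)_{P_j}\cdot\deg P_j,$$
so that $e_1+\dots+e_m=\delta$. Then
$$P_1^{e_1}\cdots P_m^{e_m}\subset\bar I.$$
\end{theorem}

The ideal $\bar I$ may have embedded components of large length, and the theorem says that they require no additional factors. The closest earlier result is due to Amoroso. In the form given in \cite[Section 4]{Ko2}, it places the same product in the integral closure of the ideal generated by the cones over a cycle. Koll\'ar \cite{Ko2} removes integral closures by the Brian\c{c}on--Skoda theorem, which multiplies the exponents by the number of variables.

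We start instead from the Cayley--Hamilton theorem over a Noether normalization, as Vasconcelos \cite{Va} did to bound reduction numbers in characteristic zero. We factor the Cayley--Hamilton identity over a finite extension, so that each factor can be given its own argument. The factored identity holds only up to torsion. The torsion is removed by the argument that proves the vanishing theorem for maps of Tor \cite{HH,HM}.

Recall that an algebra $C$ over a noetherian local ring $(B,\mathfrak m)$ is a \emph{big Cohen--Macaulay algebra} if $C\neq\mathfrak mC$ and every system of parameters of $B$ is a regular sequence on $C$. We use the following theorem. It is due to Hochster and Huneke \cite[3.9]{HH} for rings containing a field, and to Andr\'e \cite[Theorem 1.1.1]{An} in general.

\begin{theorem}[Hochster--Huneke, Andr\'e]\label{bigCM}
Let $B\to B'$ be a local homomorphism of complete noetherian local domains. There are big Cohen--Macaulay algebras $C$ over $B$ and $C'$ over $B'$, together with a homomorphism of $B$-algebras $C\to C'$.
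\end{theorem}

We also use the fact that a big Cohen--Macaulay algebra over a regular local ring is faithfully flat; see \cite[Section 2.4]{An}.

\subsection{The discretely valued case}

\begin{lemma}\label{discrete}
Theorem \ref{limit} holds when $\cO$ is a complete discrete valuation ring.
\end{lemma}

\begin{proof}
Let $\pi$ be a uniformizer. Put $R=\cO[x]/(I\cap\cO[x])$ and $\bar R=R/\pi R=k[x]/\bar I$. We regard $P_1,\dots,P_m$ also as primes of $\bar R$ and of $R$.

\emph{Step 1: Noether normalization.} Choose linear forms $z_1,\dots,z_r\in\cO[x]$ whose reductions are a system of parameters of $\bar R$. By Nakayama's lemma, $R/(z)R$ vanishes in large degrees. So $R$ is finite over the polynomial ring $A=\cO[z_1,\dots,z_r]$. Since $R\subset R[1/\pi]=K[x]/I$ and $I$ is unmixed, $R$ is a torsion-free $A$-module of rank $\delta$. Fix an injective $A$-linear map
$$\iota:R\to A^\delta.$$
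The primes of $R$ lying over $\pi A$ are exactly $P_1,\dots,P_m$.

\emph{Step 2: A factored identity.} Let $\hat A=\cO[[z_1,\dots,z_r]]$, and let $\Omega$ be an algebraic closure of its fraction field. The commutative $\Omega$-algebra $E=R\otimes_A\Omega$ has dimension $\delta$. It has a chain of ideals
$$E=E_0\supset E_1\supset\dots\supset E_\delta=0$$
with one-dimensional quotients. The ring $R$ acts on $E_{i-1}/E_i$ through an $A$-algebra homomorphism $\chi_i:R\to\Omega$. Let $B\subset\Omega$ be the ring generated by $\hat A$ and the images of all the $\chi_i$. It is a domain finite over $\hat A$, hence a complete noetherian local domain.

For $f_1,\dots,f_\delta\in R$, consider the element
\begin{equation}\label{xi}
\xi=\prod_{i=1}^\delta\bigl(f_i\otimes1-1\otimes\chi_i(f_i)\bigr)\in R\otimes_AB.
\end{equation}
Its $i$-th factor maps $E_{i-1}$ into $E_i$. Hence the image of $\xi$ in $E$ is zero. Since $B^\delta\subset\Omega^\delta$, it follows that
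\begin{equation}\label{torsion}
(\iota\otimes1)(\xi)=0\quad\text{in }B^\delta.
\end{equation}

\emph{Step 3: Matching factors with components.} Choose a prime $Q$ of $B$ lying over $\pi\hat A$, and put $\fp_i=\chi_i^{-1}(Q)$. This prime lies over $\pi A$, so it is one of the $P_j$. We claim that $P_j$ occurs exactly $e_j$ times in the list $\fp_1,\dots,\fp_\delta$.

The localization $A_{(\pi)}$ is a discrete valuation ring with residue field $k(z)$, and $R\otimes_AA_{(\pi)}$ is free of rank $\delta$ over it. By Step 2, the characteristic polynomial of an element $f\in R$ on this module is $\prod_i(T-\chi_i(f))$. Its reduction modulo $QB_Q$ is the characteristic polynomial of $f$ on
$$\bar R\otimes_{k[z]}k(z)=\bar R_{P_1}\times\dots\times\bar R_{P_m}.$$
The residue field of $P_j$ has degree $\deg P_j$ over $k(z)$, so the $j$-th factor has dimension $e_j$. Take $f$ in $P_j$ and in no other $P_l$. It is nilpotent on the $j$-th factor and invertible on the others. Thus $0$ is a root of multiplicity $e_j$ of the reduced polynomial. This multiplicity is also the number of $i$ with $\chi_i(f)\in Q$, that is, with $\fp_i=P_j$. The claim follows.

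\emph{Step 4: Removing the torsion.} By Step 3, it remains to show that $f_1\cdots f_\delta$ is zero in $\bar R$ whenever $f_i\in\fp_i$ for all $i$. Form $\xi$ from these elements as in \eqref{xi}.

Apply Theorem \ref{bigCM} to $B\to B/Q$, obtaining $C\to C'$. The ring $B$ is a finite extension of $\hat A$, and $B/Q$ is a finite extension of $k[[z]]$. Systems of parameters remain systems of parameters in these extensions. So $C$ and $C'$ are big Cohen--Macaulay algebras over the regular rings $\hat A$ and $k[[z]]$, and they are faithfully flat over them.

In particular $C$ is flat over $A$, so $\iota\otimes1:R\otimes_AC\to C^\delta$ is injective. By \eqref{torsion}, the image of $\xi$ in $R\otimes_AC$ is zero. Hence so is its image in
$$R\otimes_AC'=\bar R\otimes_{k[z]}C'.$$
Each $\chi_i(f_i)$ lies in $Q$ and so vanishes in $C'$. Therefore this last image is $f_1\cdots f_\delta\otimes1$. Finally, both maps
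$$\bar R\to\bar R\otimes_{k[z]}k[[z]]\to\bar R\otimes_{k[z]}C'$$
are injective. The first embeds a finitely generated graded module in its completion, and the second is injective by faithful flatness. Thus $f_1\cdots f_\delta=0$ in $\bar R$.
\end{proof}

\subsection{Arbitrary valuations}

\begin{proof}[Proof of Theorem \ref{limit}]
Choose forms $g_1,\dots,g_t\in I\cap\cO[x]$ that generate $I$ and whose reductions generate $\bar I$. Take the subring of $\cO$ generated by their coefficients, and localize it at its intersection with the maximal ideal of $\cO$. The result is a noetherian local domain $\Lambda$, with fraction field $K_0\subset K$ and residue field $k_0\subset k$.

There is an injective local homomorphism from $\Lambda$ to a discrete valuation ring. If $\Lambda$ is a field, use $\Lambda[[T]]$, and otherwise use \cite[Tag 00PH]{St}. Let $k_1$ be an algebraically closed extension of $k_0$ containing both $k$ and the residue field of this ring. Enlarging the residue field \cite[Theorem 29.1]{Ma} and completing, we get an injective local homomorphism $\Lambda\to\cO_1$, where $\cO_1$ is a complete discrete valuation ring with residue field $k_1$.

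Let $K_1$ be the fraction field of $\cO_1$, and let $J\subset K_1[x]$ be generated by $g_1,\dots,g_t$. The ideals $I$ and $J$ are extended from the same ideal of $K_0[x]$. So $J$ is unmixed and has the same Hilbert function as $I$. Its reduction $\bar J$ contains the reductions of the $g_i$, hence contains $\bar I\,k_1[x]$. Comparing Hilbert functions gives $\bar J=\bar I\,k_1[x]$.

Since $k$ is algebraically closed, the minimal primes of $\bar J$ of dimension $r$ are the ideals $P_j\,k_1[x]$, with the same numbers $e_j$. Lemma \ref{discrete} gives $P_1^{e_1}\cdots P_m^{e_m}\subset\bar I\,k_1[x]$. Intersecting with $k[x]$ finishes the proof.
\end{proof}

\section{Tropical bases of optimal degree}

\subsection{Unmixed ideals}

The ideal of an irreducible variety is unmixed, so the following theorem applies to it. Reducible varieties are covered in the next subsection.

\begin{theorem}\label{main}
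Let $K$ be any valued field, and let $I\subset K[x]$ be an unmixed homogeneous ideal of degree $\delta$. Then the circuits of $I_\delta$ form a tropical basis of $I$.
\end{theorem}

\begin{proof}
Let $w\notin\cT(I)$, and let $h\in I$ be a witness for $w$, with leading monomial $x^a$. By Lemma \ref{circuit}, it suffices to find a witness in $I_\delta$ after extending the field. So we may assume that $K$ is algebraically closed and that $\val$ is surjective. Then $k$ is algebraically closed as well. We will find a witness in $I_\delta$ whose leading monomial involves only variables dividing $x^a$.

First suppose $w\in\RR^n$. After multiplying each variable $x_i$ by a scalar of valuation $w_i$, we may assume $w=0$. Then $x^a\in\bar I$. So each prime $P_j$ in Theorem \ref{limit} contains a variable $x_{i_j}$ dividing $x^a$. By that theorem,
$$x_{i_1}^{e_1}\cdots x_{i_m}^{e_m}\in\bar I_\delta.$$
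Any lift of this monomial to $I_\delta\cap\cO[x]$ is a witness of the required kind.

Now let $w$ be arbitrary. Every variable dividing $x^a$ has $w_i\neq\infty$. Replace the infinite coordinates of $w$ by a large real number to get $w'\in\RR^n$. Then $h$ is a witness for $w'$ with the same leading monomial. The first case gives a witness $f\in I_\delta$ for $w'$ whose leading monomial involves only variables dividing $x^a$. Moving from $w'$ to $w$ keeps the weight of this leading term and does not lower the weight of any other term. Hence $f$ is a witness for $w$.
\end{proof}

Let $N=\binom{n+\delta-1}{\delta}$ be the number of monomials of degree $\delta$. The \emph{tropical Veronese map} $\nu:\TP^{n-1}\to\TP^{N-1}$ sends $w$ to $(u\cdot w)_{|u|=\delta}$. Forms of degree $\delta$ are linear forms on $K^N$, so Theorem \ref{main} can be restated in terms of linear spaces.

\begin{corollary}\label{veronese}
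Let $K$ be algebraically closed, and let $X\subset\PP^{n-1}$ be an irreducible variety of degree $\delta$. Let $L\subset K^N$ be the linear span of its $\delta$-th Veronese image. A point $w$ lies in the tropical variety of $X$ if and only if $\nu(w)$ lies in the tropical linear space of $L$. In particular, the tropical Pl\"ucker vector of $L$ determines the tropical variety of $X$ as a set.
\end{corollary}

\begin{proof}
The orthogonal complement of $L$ is $I(X)_\delta$. So the tropical linear space of $L$ is cut out by the circuits of $I(X)_\delta$, read as linear forms. The preimage under $\nu$ of the tropical hyperplane of such a circuit $f$ is $\cT(f)$.
\end{proof}

\begin{problem}
Does the tropical Pl\"ucker vector of $L$ also determine the multiplicities on the maximal cells of the tropical variety?
\end{problem}

\subsection{Arbitrary ideals}

For an associated prime $P$ of $I$, let $\mu_P$ be the length of the largest submodule of finite length in $(K[x]/I)_P$. The \emph{arithmetic degree} of $I$ is $\adeg I=\sum_P\mu_P\deg P$. For the ideal of a variety, it is the sum of the degrees of the irreducible components, whatever their dimensions. It is known that $\prod_PP^{\mu_P}\subset I$; see \cite{STV} or \cite[Section 2]{Ko2}.

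\begin{corollary}
Let $I$ be a proper homogeneous ideal, and let $D\geq\adeg I$. Then the circuits of $I_D$ form a tropical basis of $I$.
\end{corollary}

\begin{proof}
Let $w\notin\cT(I)$. Each associated prime $P$ is homogeneous and contains $I$, so $w\notin\cT(P)$. By Theorem \ref{main}, there is a witness $f_P\in P$ of degree $\deg P$. Then $\prod_Pf_P^{\mu_P}$ is a witness in $I$ of degree $\adeg I$. Raise its degree to $D$ and apply Lemma \ref{circuit}.
\end{proof}

\subsection{Ideals given by generators}

Theorem \ref{main} includes points with infinite coordinates. This lets us treat an ideal directly from its generators, without knowing its associated primes.

\begin{theorem}\label{generators}
Let $I\subset K[x_1,\dots,x_n]$ be generated by forms $f_1,\dots,f_s$ of degrees $d_1\geq\dots\geq d_s\geq1$, and let $D\geq d_1d_2\cdots d_{\min(s,n)}$. Then the circuits of $I_D$ form a tropical basis of $I$.
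\end{theorem}

\begin{proof}
Let $w\notin\cT(I)$. By Lemma \ref{circuit}, we may assume that $K$ is algebraically closed, and it suffices to find a witness in $I$ of degree $d_1\cdots d_{\min(s,n)}$.

\emph{Case 1: $s\leq n$.} Introduce variables $y_1,\dots,y_s$ of degree one, and let
$$J=(f_1-y_1^{d_1},\dots,f_s-y_s^{d_s})\subset K[x,y].$$
The quotient $K[x,y]/J$ is free of rank $d_1\cdots d_s$ over $K[x]$. So $J$ is unmixed of that degree. A form $g(x,y)$ is a witness for $(w,\infty,\dots,\infty)$ if and only if $g(x,0)$ is a witness for $w$. Setting $y=0$ maps $J$ onto $I$, so $(w,\infty,\dots,\infty)\notin\cT(J)$. Theorem \ref{main} gives a witness $g\in J$ of degree $d_1\cdots d_s$, and $g(x,0)\in I$ is the one we want.

\emph{Case 2: $s>n$.} We use the standard reduction to $n$ equations. For $i=1,\dots,n$ in turn, let $g_i=f_i+\sum_{j>i}a_{ij}f_j$, where $a_{ij}$ is a general form of degree $d_i-d_j$. We have $I=(g_1,\dots,g_{i-1},f_i,\dots,f_s)$. So $g_i$ does not vanish identically on any component of $V(g_1,\dots,g_{i-1})\subset K^n$ that is not contained in $V(I)$. By induction, every component of $V(g_1,\dots,g_i)$ not contained in $V(I)$ has codimension $i$. For $i=n$ there is no such component, since a cone of codimension $n$ is the origin.

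Thus $(g_1,\dots,g_n)\subset I$ has the same radical as $I$. It contains a power of a witness for $w$, and Case 1 applies to it.
\end{proof}

The space $I_D$ is the row space of the Macaulay matrix, whose rows are the coefficient vectors of the products $x^uf_i$ of degree $D$. So a tropical basis consists of the vectors of minimal support in the row space of one explicit matrix. No Gr\"obner basis is needed, and the same tropical basis works for every valuation on $K$.

\subsection{Complete intersections}

The degree $\delta$ is clearly needed for a hypersurface. We now show that Theorem \ref{main} is optimal in every codimension, and that Theorem \ref{generators} is optimal for all $d_1,\dots,d_s$ when $s<n$. The construction adapts the usual extremal example for the effective Nullstellensatz; see \cite{Ko1}.

\begin{proposition}\label{sharp}
Let $1\leq s<n$, let $d_1,\dots,d_s\geq1$, and put $\delta=d_1\cdots d_s$. Over every valued field there is a complete intersection $I$ of forms of degrees $d_1,\dots,d_s$ such that every tropical basis of $I$ contains a form of degree at least $\delta$. If the valuation is non-trivial, then $I$ can be chosen to define a smooth subvariety of $\PP^{n-1}$.
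\end{proposition}

\begin{proof}
Put $\ell_i=x_i-x_n$ for $i<s$, and $\ell_s=x_s$. Let $J\subset k[x]$ be generated by
$$f_1=\ell_1^{d_1},\qquad f_i=\ell_i^{d_i}-\ell_{i-1}x_n^{d_i-1}\quad(2\leq i\leq s).$$
Its radical is $(\ell_1,\dots,\ell_s)$. So $J$ is a complete intersection and contains a power of $x_s$.

Define a homomorphism $k[x]\to k[t]/(t^\delta)$ by $\ell_i\mapsto t^{d_{i+1}\cdots d_s}$ for $i\leq s$, and $x_j\mapsto1$ for $j>s$. It kills $J$, sends $x_s$ to $t$, and sends every other variable to a unit. Hence every monomial in $J$ is divisible by $x_s^\delta$.

Let $I$ be generated by any forms in $\cO[x]$ lifting $f_1,\dots,f_s$. Since $\bar I\supset J$, the ideal $I$ has codimension $s$. It is therefore a complete intersection with the same Hilbert function as $J$, and so $\bar I=J$. By \eqref{monomial}, the point $0$ lies outside $\cT(I)$, and every witness for it in $I$ has degree at least $\delta$.

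If the valuation is non-trivial, the maximal ideal of $\cO$ is infinite. The lifts are then Zariski dense among all tuples of forms of the given degrees. By Bertini's theorem, some lift defines a smooth variety.
\end{proof}

Tropical linear spaces are cut out by circuits even when they are not realizable, and they are exactly the effective tropical cycles of degree one \cite{Fi}. Our proof applies only to tropical varieties that come from ideals.

\begin{problem}
Is the support of every effective tropical cycle of degree $\delta$ an intersection of tropical hypersurfaces of degree $\delta$?
\end{problem}

\section{Amoebas of complex varieties}

Theorem \ref{limit} also has a consequence for the usual absolute value on $\CC$. The \emph{amoeba} of a complex variety $X\subset\PP^{n-1}$ is the set of vectors $(\log|p_1|,\dots,\log|p_n|)\in\RR^n$, where $p\in(\CC^*)^n$ represents a point of $X$. A form $\sum c_ux^u$ is \emph{lopsided} at $a\in\RR^n$ if one of the numbers $|c_u|e^{u\cdot a}$ exceeds the sum of the others.

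Purbhoo \cite{Pu} showed that a point lies outside an amoeba if and only if some polynomial in the ideal is lopsided there. The degree of this polynomial depends on the point. Beyond a bounded distance from the amoeba, the degree of $X$ is enough.

\begin{corollary}\label{amoeba}
For all $n$ and $\delta$ there is a constant $\rho$ with the following property. If $X\subset\PP^{n-1}$ is an irreducible complex variety of degree $\delta$, and $a$ has distance more than $\rho$ from its amoeba, then some form of degree $\delta$ vanishing on $X$ is lopsided at $a$.
\end{corollary}

\begin{proof}
If $X$ lies in a coordinate hyperplane, a power of a variable will do. Suppose the statement fails for the remaining varieties. After scaling the variables, we get a sequence $X_1,X_2,\dots$ of varieties meeting the torus, such that the distance from $0$ to the amoeba of $X_i$ tends to infinity, and no form in $I(X_i)_\delta$ is lopsided at $0$.

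Irreducible varieties of degree $\delta$ in $\PP^{n-1}$ have only finitely many Hilbert polynomials. So, after passing to a subsequence, the pairs $(X_i,I(X_i)_\delta)$ lie in one product of a Hilbert scheme and a Grassmannian, and converge there to a pair $(Y,W)$. By flatness of the universal family, every point of $Y$ is a limit of points of the $X_i$. The amoebas move off to infinity, so $Y$ does not meet the torus.

The pairs $(X,I(X)_\delta)$ with $X$ geometrically integral form a locally closed subset of this product, and $(Y,W)$ lies in its closure. Hence there is a $\CC[[t]]$-point of the product whose closed point is $(Y,W)$ and whose generic point is such a pair. The generic point gives a prime ideal $I\subset\CC((t))[x]$ of degree $\delta$. Its reduction $\bar I$ defines $Y$ and satisfies $\bar I_\delta=W$.

Each minimal prime of $\bar I$ contains a variable, so $W$ contains a monomial by Theorem \ref{limit}. There are forms in $I(X_i)_\delta$ converging to this monomial. They are lopsided at $0$ for large $i$, a contradiction.
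\end{proof}

\begin{problem}
How does the best constant $\rho$ in Corollary \ref{amoeba} grow with $n$ and $\delta$?
\end{problem}

\end{document}
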